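\documentclass[letterpaper,11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bvp}{\bar\varphi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\ba}{\mathbf a}
\newcommand{\sep}{\mathfrak s}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

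\begin{document}

\title[CLT rates for hyperbolic flows]{Berry-Esseen estimates for hyperbolic flows without mixing assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the central limit theorem (CLT) for a hyperbolic flow holds at the same rate as for independent summands. The bound is uniform over convex subsets of $\R^d$, is given by a truncated moment of the return time, and requires no mixing of the flow. A converse shows that the resulting polynomial rates are sharp. As applications we obtain
(1) CLT rates for nonuniformly hyperbolic maps, including maps with slowly contracting stable manifolds, and
(2) the rate $t^{-1/2}$ for all Axiom A flows and for the finite horizon Lorentz gas in continuous time.
\end{abstract}

\maketitle

\section{Introduction}

A {\it suspension flow} is built from a measure preserving map $F$ of a probability space $(Y,\mu)$, not necessarily invertible, and a roof function $\vp:Y\to(0,\infty)$ with finite mean $\bvp$. The flow $(T_t)_{t\ge0}$ moves the points of $Y^\vp=\{(y,u):0\le u<\vp(y)\}$ upwards at unit speed, with $(y,\vp(y))$ identified with $(Fy,0)$. It preserves the probability measure $\P=(\mu\times\mathrm{Leb})/\bvp$. We call the piece of an orbit between two successive visits to the base a {\it lap}. Given a bounded measurable $v:Y^\vp\to\R^d$ with $\E[v]=0$, let
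\[
S_t=\int_0^t v\circ T_s\,\dd s,\qquad V(y)=\int_0^{\vp(y)}v(y,u)\,\dd u,\qquad f=(V,\vp).
\]
Thus $f\in\R^{d+1}$ records the contribution and the duration of a lap.

Suppose that $Y$ is partitioned into sets of positive measure $\mu(a)$, labelled by the letters $a$ of a countable alphabet $\cA$. Let $a_n(y)$ be the label of $F^ny$. For sequences $\by,\by'\in X:=\cA^{\{0,1,\dots\}}$, let $\sep(\by,\by')$ be the first index at which they differ. We express hyperbolicity by two conditions, in which $\theta\in(0,1)$ and $C_0<\infty$ are constants and $m:\cA\to[1,\infty)$ is a weight.
\begin{itemize}
\item[(G)] The conditional probability of $a_0=a$ given $(a_1,a_2,\dots)=\by$ has a positive version $p(a\by)$ with
$|\log p(a\by)-\log p(a\by')|\le C_0\theta^{\sep(\by,\by')}$.
\item[(H)] For $y,y'$ outside a null set, $|f(y)|\le m(a_0(y))$, and
\[
|f(F^ny)-f(F^ny')|\le m(a_n(y))\,\theta^n\quad\text{if } a_j(y)=a_j(y')\text{ for }0\le j\le 2n.
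\]
\end{itemize}
Condition (G) says that the labels are generated by a Gibbs--Markov map with full branches. The following processes are of this type.
\begin{enumerate}[i)]
\item Renewal reward processes, where the labels are i.i.d.\ and $f$ is a function of $a_0$. The laps need not have integer length.
\item Birkhoff sums for maps modelled by Young towers. Here $\vp$ is the return time and $m$ is a multiple of it (Section~\ref{sec:maps}).
\item Time integrals along Axiom A flows, and the position of a particle in a periodic Lorentz gas (Section~\ref{sec:flows}).
\end{enumerate}

If $\sum_a\mu(a)m(a)^2<\infty$, then the limit
\begin{equation}\label{eq:Sigma}
\Sigma=\frac1{\bvp}\lim_{n\to\infty}\frac1n\Cov_\mu\Bigl(\sum_{j<n}V\circ F^j\Bigr)
\end{equation}
exists (see Section~\ref{sec:ops}), and $S_t/\sqrt t$ is asymptotically normal with covariance $\Sigma$. CLTs of this kind go back to Ratner \cite{Ra}; see also \cite{MT,MV}. Let $\gamma_t$ be the centered Gaussian law with covariance $t\Sigma$, and put
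\[
\Delta(t)=\sup\bigl\{|\P(S_t\in A)-\gamma_t(A)|:\ A\subset\R^d\text{ closed and convex}\bigr\}.
\]
Our main result bounds this error.

\begin{thm}\label{th:main}
Assume {\rm(G)} and {\rm(H)}, that $\sum_a\mu(a)m(a)^2<\infty$, and that $\Sigma$ is positive definite. Then there is a constant $C<\infty$ such that for all $t\ge1$,
\begin{equation}\label{eq:main}
\Delta(t)\le C\e(t),\qquad\text{where }\ \e(t):=\sum_{a\in\cA}\mu(a)\,m(a)^2\min\Bigl\{1,\frac{m(a)}{\sqrt t}\Bigr\}.
\end{equation}
In particular, as $t\to\infty$,
\[
\Delta(t)=\begin{cases}
O(t^{-1/2})&\text{if }\sum_a\mu(a)m(a)^3<\infty,\\
O(t^{-1/2}\log t)&\text{if }\mu(m(a_0)>x)=O(x^{-3}),\\
O(t^{-\delta/2})&\text{if }\mu(m(a_0)>x)=O(x^{-2-\delta})\text{ with }\delta\in(0,1).
\end{cases}
\]
\end{thm}

The function $\e(t)$ is the one that appears in Osipov's bound for independent summands \cite[Chapter V]{Pet}. The rate $t^{-1/2}$ cannot be improved in general: if $\vp\equiv1$ and $v=\pm1$ according to a fair coin tossed once per lap, then $S_n$ has an atom of mass at least $c/\sqrt n$. The rates $t^{-\delta/2}$ are sharp whenever $|V|$ and $m$ have comparable tails. This follows from the next result, which is an analogue of a theorem of Ibragimov \cite{Ib}.

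\begin{thm}\label{th:converse}
Under the assumptions of Theorem~\ref{th:main}, let $\delta\in(0,1)$. If $\Delta(t)=O(t^{-\delta/2})$, then $\mu(|V|>x)=O(x^{-2-\delta})$. The same holds with $o$ in place of $O$ in both statements.
\end{thm}

Much is known about such rates in discrete time. For scalar observables of uniformly hyperbolic maps the rate $n^{-1/2}$ is classical \cite{GH}. P\`ene \cite{P05} treated the collision map of the Sinai billiard, and Gou\"ezel \cite{Go} found the rates for scalar observables on mixing expanding Young towers with polynomial tails.

Less is known for flows. The usual passage from the base map to the flow replaces the number of laps by its mean. This changes $S_t$ by an amount of order $t^{1/4}$, and so limits the rate to about $t^{-1/4}$. For the billiard flow, P\`ene \cite{P02} obtained $t^{-1/4+\eta}$ for every $\eta>0$, and the recent bounds of Melbourne and Wang \cite{MW} in the functional CLT for flows have the same exponent. Couplings of whole paths with Brownian motion, as in \cite{CDKM20,CDKM23}, lose at least a logarithm. Finer results for flows, such as \cite{LBP,Iw,DN,DNP}, either use mixing or a non-resonance property of the roof, or give no rate. However, an Axiom A flow may fail to mix, or may mix arbitrarily slowly \cite{Po}. To our knowledge the rate $t^{-1/2}$ was open for general Anosov flows and for the Lorentz gas, even when $d=1$.

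Our proof brings to flows the method that Bolthausen \cite{Bo} and Guo and Peterson \cite{GP} developed for regenerative processes. The elapsed time is treated as one more coordinate of a sum over laps. One proves a {\it semi-local} estimate, which is local in this coordinate, is integrated in the others, and decays quadratically away from the mean. That decay allows the errors to be added over the number of laps.

In \cite{Bo,GP} the laps are independent and have integer length. Here they are dependent, and their total length need not obey any local limit theorem. We handle the dependence with an operator acting on the past and the future together. We avoid all arithmetic properties of $\vp$ by blurring the observation time by a random amount of order one, and by making the number of laps Poisson. The truncation and smoothing are modelled on the theory for independent vectors in \cite{BR}.

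\subsection{Outline of the paper}

Sections~\ref{sec:maps} and~\ref{sec:flows} contain the applications to maps and to flows. The semi-local estimate, Theorem~\ref{th:semilocal}, is proved in Section~\ref{sec:semilocal}. In Section~\ref{sec:proof} we deduce Theorem~\ref{th:main} from it and prove Theorem~\ref{th:converse}. Section~\ref{sec:disc} lists some questions that remain.

The letters $c$ and $C$ stand for positive constants that may change at each occurrence. They may depend on the flow and on $v$, but never on $t$, on a label or on a convex set. For $z,w\in\C^{d+1}$ we write $z\cdot w=\sum_j z_jw_j$, without conjugation.

\section{Application to nonuniformly hyperbolic maps}\label{sec:maps}

Let $T$ be a map of a metric space $M$. We say that $T$ has a {\it Young structure} if there are a set $Y\subset M$ with a labelled partition, a return time $\tau:Y\to\{1,2,\dots\}$ depending only on the label, and a probability measure $\mu$ on $Y$, such that $F=T^\tau$ preserves $\mu$ and (G) holds. If $\tau$ has finite mean $\bar\tau$, then $T$ preserves the probability measure $\mu_T=\bar\tau^{-1}\sum_{j\ge0}T^j_*(\mu|_{\{\tau>j\}})$.

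Call a bounded function $\psi$ on $M$ {\it dynamically H\"older} if for some $\theta<1$,
\begin{equation}\label{eq:dynH}
|\psi(T^jF^ny)-\psi(T^jF^ny')|\le C\theta^n,\qquad 0\le j<\tau(F^ny),
\end{equation}
whenever $y$ and $y'$ have the same labels up to time $2n$. In the towers of \cite{Y98,Y99,MV} the distance between the two points in \eqref{eq:dynH} is exponentially small in $n$, so bounded H\"older functions have this property. Let
\[
\e_\tau(t)=\int\tau^2\min\{1,\tau/\sqrt t\}\,\dd\mu .
\]

\begin{cor}\label{cor:maps}
Suppose that $T$ has a Young structure with $\tau\in L^2(\mu)$. Let $\psi:M\to\R^d$ be dynamically H\"older with $\int\psi\,\dd\mu_T=0$. Define $\Sigma$ by \eqref{eq:Sigma} with $\vp=\tau$ and $V=\sum_{j<\tau}\psi\circ T^j$, and assume it is positive definite. Then for all $n\ge1$ and all closed convex $A$,
\[
\Bigl|\mu_T\Bigl(\sum_{j<n}\psi\circ T^j\in A\Bigr)-\gamma_n(A)\Bigr|\le C\e_\tau(n).
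\]
\end{cor}

\begin{proof}
Take $v(y,u)=\psi(T^{\lfloor u\rfloor}y)$. Summing \eqref{eq:dynH} over $j$ gives (H) with $m=C\tau$, so that $\e(t)\le C\e_\tau(t)$. Under $\P$ the point $x=T^{\lfloor u\rfloor}y$ has law $\mu_T$, and $S_n$ differs from $\sum_{j<n}\psi(T^jx)$ by at most $2\|\psi\|_\infty$. The claim follows from Theorem~\ref{th:main} and Lemma~\ref{lem:smooth} below, applied with a constant $R$.
\end{proof}

\begin{rem}
Condition \eqref{eq:dynH} asks for contraction only at the returns to $Y$. This covers Bunimovich flowers, dispersing billiards with flat points and the system of two falling balls. For these systems the standard reduction to an expanding tower is a known difficulty \cite{CDKM23}, so \cite{Go} does not apply directly. On expanding towers with $d=1$, the results of \cite{Go} can be better than ours if $|V|$ is much smaller than $\tau$.
\end{rem}

\section{Application to flows: Axiom A and the Lorentz gas}\label{sec:flows}

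Let $T$ have a Young structure, and consider the suspension over $(M,T,\mu_T)$ with a roof $h>0$. For an observable $v$ of this flow put $v_h(x)=\int_0^{h(x)}v(x,u)\,\dd u$.

\begin{cor}\label{cor:flows}
Suppose that $\tau\in L^2(\mu)$, that $v$ is bounded with mean zero, and that $h$ and $v_h$ are dynamically H\"older. If $\Sigma$ is positive definite, then $\Delta(t)\le C\e_\tau(t)$ for all $t\ge1$.
\end{cor}

\begin{proof}
The flow is a measure preserving factor of the suspension over $F$ with roof $\vp=\sum_{j<\tau}h\circ T^j$, and the lift of $v$ has $V=\sum_{j<\tau}v_h\circ T^j$. By \eqref{eq:dynH}, condition (H) holds with $m=C\tau$.
\end{proof}

\begin{cor}\label{cor:examples}
We have $\Delta(t)\le Ct^{-1/2}$ for all $t\ge1$ in each of the following cases.
\begin{enumerate}
\item The flow is an Axiom A flow on a nontrivial basic set (for instance, a transitive Anosov flow), $\P$ is the equilibrium state of a H\"older potential, and $v$ is H\"older with mean zero and positive definite $\Sigma$.
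\item The flow is the planar periodic Lorentz gas with finite horizon and disjoint $C^3$ scatterers of positive curvature, $\P$ is the Liouville measure on one cell, and $S_t\in\R^2$ is the displacement of the particle at time $t$. The same holds if $S_t$ is the integral of a periodic H\"older observable with mean zero and positive definite $\Sigma$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By \cite{Bow,BoRu}, the flow is a H\"older factor of a suspension with H\"older roof over a transitive subshift of finite type $T$, and $\P$ comes from a Gibbs measure of $T$. Let $Y$ be a one-letter cylinder, let $\tau$ be the first return time, and label each point by its first return word. The Gibbs property gives (G) and an exponential tail for $\tau$. The two points in \eqref{eq:dynH} agree in the coordinates $-n,\dots,n$, so $h$ and $v_h$ are dynamically H\"older. Now apply Corollary~\ref{cor:flows}.

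(2) The collision map $T$ has a Young structure with an exponential tail \cite{Y98}. The two points in \eqref{eq:dynH} are exponentially close and lie in the same domain of continuity of $T$. On these domains the free flight time $h$, the free flight vector, and $v_h$ for H\"older $v$ are all H\"older \cite{CM}. The displacement is the integral of the velocity, for which $v_h$ is the free flight vector, and its diffusion matrix $\Sigma$ is positive definite \cite{BSC}. Corollary~\ref{cor:flows} applies again.
\end{proof}

\begin{rem}
For an example with slower rates, let $T$ be the intermittent map of \cite{LSV} with parameter $\alpha\in(0,\frac12)$ and neutral fixed point $0$, and let $h$ and $v_h$ be H\"older. The first return time to $[\frac12,1]$ has a tail of order $x^{-1/\alpha}$. If $\Sigma$ is positive definite, Corollary~\ref{cor:flows} gives the rate $t^{-1/2}$ for $\alpha<\frac13$ and the rate $t^{1-1/(2\alpha)}$ for $\alpha>\frac13$. If moreover $v_h(0)\ne0$, then $V=\tau v_h(0)+o(\tau)$ for large $\tau$. Theorem~\ref{th:converse} then shows that the second rate cannot be improved.
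\end{rem}

\section{A non-uniform semi-local estimate for sums over laps}\label{sec:semilocal}

From now on the assumptions of Theorem~\ref{th:main} are in force. The function $\e$ is non-increasing and tends to zero, and
\begin{equation}\label{eq:eps}
\e(t)\ge t^{-1/2}\quad(t\ge1),\qquad\qquad \e(t/L^2)\le L\,\e(t)\quad(L\ge1).
\end{equation}
Let $\bar f=\int f\,\dd\mu=(0,\bvp)$ and
\[
\pi_a=\frac1{\bvp}\int_{\{a_0=a\}}\vp\,\dd\mu,\qquad W_a=\mu(a)m(a)^2 .
\]
Then $\sum_a\pi_a=1$, $\sum_aW_a<\infty$ and $\pi_am(a)\le W_a/\bvp$. Define a symmetric matrix $\Gamma$ by
\begin{equation}\label{eq:Gamma}
z\cdot\Gamma z=\int(z\cdot f)^2\,\dd\mu+2\sum_{n\ge1}\Cov_\mu(z\cdot f,\,z\cdot f\circ F^n),\qquad z\in\R^{d+1}.
\end{equation}
We show in Section~\ref{sec:ops} that this series converges absolutely. It follows that $\Gamma=\Gamma_0+\bar f\bar f^{\,T}$, where $\Gamma_0=\lim_n n^{-1}\Cov_\mu(\sum_{j<n}f\circ F^j)$. The upper left $d\times d$ block of both $\Gamma$ and $\Gamma_0$ is $\bvp\Sigma$.

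The matrix $\Gamma_0$ may be singular, for instance if the roof is constant, but $\Gamma$ is positive definite. Indeed, $z\cdot\Gamma z=0$ forces $z_{d+1}=0$, and then $z=0$ because $\Sigma$ is positive definite. Let $\mathfrak n_r$ be the centered Gaussian density on $\R^{d+1}$ with covariance $r\Gamma$.

For $t\ge1$ set
\[
\cA_t=\{a:m(a)\le\sqrt t\},\qquad J_t=\Bigl[\frac t{2\bvp},\frac{2t}{\bvp}\Bigr],\qquad (V_k,\vp_k)=\sum_{j=1}^kf\circ F^j .
\]
For $a,b\in\cA_t$ and $k\ge0$, define a finite measure $\nu_k^{ab}$ on $\R^{d+1}$, depending on $t$, by
\[
\int\psi\,\dd\nu^{ab}_k=\int_Y\ind_{\{a_0=a,\ a_1,\dots,a_k\in\cA_t,\ a_{k+1}=b\}}\int_0^{\vp}\!\int_0^{\vp\circ F^{k+1}}\psi(V_k,\,u+\vp_k+u')\,\dd u'\,\dd u\,\dd\mu .
\]
It describes $k$ full laps placed between two incomplete laps with labels $a$ and $b$. Its Poisson mixture is
\[
\tilde\nu^{ab}_r=\sum_{k\ge0}e^{-r}\frac{r^k}{k!}\,\nu_k^{ab}.
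\]

\begin{thm}\label{th:semilocal}
There are a Schwartz probability density $K$ on $\R^{d+1}$ and constants $C,t_0$ such that for all $t\ge t_0$, $r\in J_t$, $a,b\in\cA_t$ and $s\in\R$,
\[
\int_{\R^d}\Bigl|(K*\tilde\nu_r^{ab})(x,s)-\bvp^2\pi_a\pi_b\,\mathfrak n_r(x,s-r\bvp)\Bigr|\,\dd x
\le\frac{CW_aW_b\,\e(t)}{\sqrt t}\Bigl(1+\frac{(s-r\bvp)^2}t\Bigr)^{-1}.
\]
\end{thm}

The last factor is the same weight as in the semi-local bounds of \cite{Bo,GP}. In \cite{GP} it comes from a careful study of second derivatives of characteristic functions. Here the restriction to $\cA_t$ makes the transforms holomorphic, so their derivatives can be bounded by Cauchy's formula.

\subsection{Transfer operators}\label{sec:ops}

Let $\Omega=\cA^\Z$, with the shift $\sigma$ and the stationary extension of the law of the labels. Expectation on $\Omega$ is written $E$. By (G), every finite word has positive probability.

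\begin{lem}\label{lem:model}
There is a function $\hat f:\Omega\to\R^d\times[0,\infty)$ such that $(\omega_k,\hat f(\sigma^k\omega))_{k\ge0}$ has the same law as $(a_k,f\circ F^k)_{k\ge0}$ under $\mu$. It satisfies $|\hat f(\omega)|\le m(\omega_0)$, and $|\hat f(\omega)-\hat f(\omega')|\le Cm(\omega_0)\theta^n$ if $\omega$ and $\omega'$ agree on $[-n,n]$.
\end{lem}

\begin{proof}
Let $f_n(\ba)$ be the average of $f\circ F^n$ over the set where $(a_0,\dots,a_{2n})=\ba$. By (H),
\begin{equation}\label{eq:fn}
|f\circ F^n-f_n(a_0,\dots,a_{2n})|\le m(a_n)\theta^n\quad\text{a.s.}
\end{equation}
Compose \eqref{eq:fn} with $F$ and compare it with \eqref{eq:fn} for $n+1$. This gives, for every $\omega$,
\[
|f_{n+1}(\omega_{-n-1},\dots,\omega_{n+1})-f_n(\omega_{-n},\dots,\omega_n)|\le2m(\omega_0)\theta^n .
\]
Hence $\hat f(\omega)=\lim_nf_n(\omega_{-n},\dots,\omega_n)$ exists and obeys the stated bounds. The equality of finite dimensional distributions follows from stationarity on letting $n\to\infty$ in \eqref{eq:fn}.
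\end{proof}

We write $f=(V,\vp)$ for $\hat f$ as well. For $U:\Omega\to\C$, let $|U|_a$ be the sum of $\sup_{\omega_0=a}|U(\omega)|$ and the least $L$ such that $|U(\omega)-U(\omega')|\le L\theta^n$ whenever $n\ge0$, $\omega_0=a$, and $\omega,\omega'$ agree on $[-n,n]$. Put $\|U\|_*=\sum_a\mu(a)|U|_a$. By the mean value theorem, for a smooth function $\Phi$,
\begin{equation}\label{eq:comp}
|\Phi\circ f|_a\le C\sup\bigl\{|\Phi(w)|+m(a)|\nabla\Phi(w)|:\ |w|\le m(a),\ w_{d+1}\ge0\bigr\}.
\end{equation}

Split $\omega$ into its past $\bx=(\omega_{-1},\omega_{-2},\dots)$ and its future $\by=(\omega_0,\omega_1,\dots)$, so that $\sigma(\bx,a\by)=(a\bx,\by)$. Give $X$ the metric $\vartheta^{\sep}$, where $\vartheta=\sqrt\theta$. Let $\cE$ be the Banach algebra of bounded Lipschitz functions $X\to\C$. Let $\cB$ be the Banach space of bounded Lipschitz maps $\by\mapsto g_\by$ from $X$ to the dual space $\cE^*$. In both cases the norm is the supremum norm plus the Lipschitz constant. Similar spaces are used for skew products in \cite{BM,GL}. For $g\in\cB$ and $h\in\cE$ define
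\[
(\cL[U]g)_\by(h)=\sum_{a\in\cA}p(a\by)\,g_{a\by}\bigl(\bx\mapsto U(\bx,a\by)h(a\bx)\bigr),\qquad \ell(g)=E[g_\by(1)],
\]
and let $\cL=\cL[1]$.

\begin{lem}\label{lem:gap}
\begin{itemize}
\item[(a)] $\|\cL[U]\|\le C\|U\|_*$.
\item[(b)] There are $g^*\in\cB$ with $\cL g^*=g^*$ and $\ell(g^*)=1$, and $q<1$, such that $\|\cL^n-\Pi\|\le Cq^n$, where $\Pi g=\ell(g)g^*$.
\item[(c)] If all the $\|U_j\|_*$ are finite, then $\ell(\cL[U_n]\cdots\cL[U_0]g^*)=E\bigl[\prod_{j=0}^nU_j\circ\sigma^j\bigr]$.
\end{itemize}
\end{lem}

\begin{proof}
For a word $\ba$ of length $n$ and probability $\mu(\ba)$, let $p_n(\ba\by)=\prod_{j<n}p(\sigma^j(\ba\by))$, and let $\check\ba$ be the reversed word. By (G), $\log p_n(\ba\,\cdot)$ has a Lipschitz constant bounded independently of $\ba$. Since $p_n(\ba\,\cdot)$ has mean $\mu(\ba)$,
\begin{equation}\label{eq:dist}
\|p_n(\ba\,\cdot)\|_\cE\le C\mu(\ba).
\end{equation}

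\noindent{\bf (a)} Replacing $\bx$ by $\bx'$ changes $U(\bx,a\by)$ by at most $|U|_a\theta^{\sep(\bx,\bx')}$, and likewise for $\by$. The mixed second difference is therefore at most
\[
2|U|_a\min\{\theta^{\sep(\bx,\bx')},\theta^{\sep(\by,\by')}\}\le2|U|_a\,\vartheta^{\sep(\bx,\bx')}\vartheta^{\sep(\by,\by')}.
\]
So $\by\mapsto U(\cdot,a\by)$ is a Lipschitz map from $X$ to $\cE$ of norm at most $C|U|_a$. Together with \eqref{eq:dist} and $\|h(a\,\cdot)\|_\cE\le\|h\|_\cE$, this proves (a).

\noindent{\bf (b)} We have
\[
(\cL^ng)_\by(h)=\sum_{\ba\in\cA^n}p_n(\ba\by)\,g_{\ba\by}\bigl(h(\check\ba\,\cdot)\bigr),
\]
so $\sup_n\|\cL^n\|<\infty$ by \eqref{eq:dist}. Write $\bar g(\by)=g_\by(1)$ and fix $\bx_0\in X$. If $\bar g=0$, we may replace $h(\check\ba\,\cdot)$ by $h(\check\ba\,\cdot)-h(\check\ba\bx_0)$, whose norm is at most $2\vartheta^n\|h\|_\cE$. Hence
\begin{equation}\label{eq:stable}
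\|\cL^ng\|\le C\vartheta^n\|g\|\qquad\text{if }\bar g=0 .
\end{equation}
Next, $\overline{\cL g}=L\bar g$, where $L\psi(\by)=\sum_ap(a\by)\psi(a\by)$. In particular $\ell\circ\cL=\ell$. The operator $L$ is the transfer operator of a Gibbs--Markov map with full branches. By \cite{AD} there is $q_1<1$ such that $\|L^n\psi-E\psi\|_\cE\le Cq_1^n\|\psi\|_\cE$.

For $\psi\in\cE$ define $\iota\psi\in\cB$ by $(\iota\psi)_\by(h)=\psi(\by)h(\bx_0)$. If $\ell(g)=0$, then $\cL^ng=\iota(L^n\bar g)+g'$. The first term has norm at most $Cq_1^n\|g\|$, while $\overline{g'}=0$ and $\|g'\|\le C\|g\|$. By \eqref{eq:stable}, $\|\cL^{2n}g\|\le C(q_1^n+\vartheta^n)\|g\|$. So $\cL$ has spectral radius less than one on $\ker\ell$. As $\cL\iota1-\iota1\in\ker\ell$, the limit $g^*=\lim_n\cL^n\iota1$ exists, and (b) follows.

\noindent{\bf (c)} Let $\mu_\by$ be the law of the past given the future $\by$, which gives mass $p_n(\ba\by)$ to the sequences beginning with $\check\ba$. The formula for $\cL^n$ shows that $g^*_\by(h)=\int h\,\dd\mu_\by$. For bounded $Z$ put $g^Z_\by(h)=\int Z(\bx,\by)h(\bx)\,\mu_\by(\dd\bx)$, so that $g^*=g^1$ and $\ell(g^Z)=E[Z]$. On the sequences beginning with $a$, the measure $\mu_\by$ is the image of $p(a\by)\mu_{a\by}$ under $\bx\mapsto a\bx$. Therefore $\cL[U]g^Z=g^{(UZ)\circ\sigma^{-1}}$ if $U$ vanishes outside one set $\{\omega_0=a\}$. Iterating proves (c) for such functions. The general case follows by summing over labels, since both sides converge absolutely.
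\end{proof}

By Lemma~\ref{lem:gap}(b) and the perturbation theory of a simple isolated eigenvalue \cite{Ka}, the following holds, after increasing $q<1$, uniformly over operators $H$ on $\cB$ of small enough norm:
\begin{gather}
(\cL+H)^k=\lambda(H)^k\,\Pi(H)+O(q^k)\quad(k\ge0),\qquad \Pi(H)=\Pi+O(\|H\|),\label{eq:pert1}\\
\lambda(H)=1+\ell(Hg^*)+\Lambda(H,H)+O(\|H\|^3).\label{eq:pert2}
\end{gather}
Here $\Lambda(H,H')=\sum_{n\ge0}\ell\bigl(H\cL^n(I-\Pi)H'g^*\bigr)$ is a bounded bilinear form. By Lemma~\ref{lem:gap}(c),
\begin{equation}\label{eq:Lambda}
\ell(\cL[U]g^*)=E[U],\qquad \Lambda(\cL[U],\cL[U])=\sum_{n\ge1}\bigl(E[U\cdot U\circ\sigma^n]-E[U]^2\bigr),
\end{equation}
and the terms of this series decay exponentially. Taking $U=z\cdot f$ justifies \eqref{eq:Sigma} and \eqref{eq:Gamma}.

\subsection{Estimates of Laplace transforms}

For $z\in\C^{d+1}$ and $a\in\cA$ let
\[
\cL_{t,z}=\cL\bigl[\ind_{\{\omega_0\in\cA_t\}}e^{z\cdot f}\bigr],\qquad
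M_a(z)=\cL\Bigl[\ind_{\{\omega_0=a\}}\int_0^\vp e^{z_{d+1}u}\,\dd u\Bigr].
\]
Lemmas~\ref{lem:model} and~\ref{lem:gap}(c) give
\begin{equation}\label{eq:laplace}
\int e^{z\cdot w}\,\tilde\nu_r^{ab}(\dd w)=\sum_{k\ge0}e^{-r}\frac{r^k}{k!}\,\ell\bigl(M_b(z)\cL_{t,z}^kM_a(z)g^*\bigr).
\end{equation}
This is an entire function of $z$, because $\nu_k^{ab}$ is supported in a ball of radius $(k+2)\sqrt t$ and has mass at most $t$. We compare it with its Gaussian counterpart by setting
\[
\Psi(z)=e^{-rz\cdot\bar f}\int e^{z\cdot w}\,\tilde\nu_r^{ab}(\dd w)-\bvp^2\pi_a\pi_b\,e^{rz\cdot\Gamma z/2}.
\]

\begin{prop}\label{prop:transform}
There are positive constants $\delta_0<\frac12$, $t_0$, $c$ and $C$ with the following property. Let $t\ge t_0$, $|z|\le\delta_0$ and $|\re z|\le t^{-1/2}$, and put $\varrho=|z|+t^{-1/2}$. Then
\begin{itemize}
\item[(a)] $\|\cL_{t,z}-\cL\|\le C\varrho$, and $\lambda=\lambda(\cL_{t,z}-\cL)$ satisfies
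\[
\bigl|\lambda-1-z\cdot\bar f-\tfrac12z\cdot\Gamma z\bigr|\le C\varrho^2\e(\varrho^{-2});
\]
\item[(b)] $|\Psi(z)|\le CW_aW_b\,\e(t)\,e^{-ct|z|^2}$ for all $r\in J_t$ and $a,b\in\cA_t$.
\end{itemize}
\end{prop}

\begin{proof}
{\bf (a)} Write $\cL_{t,z}-\cL=D_1+D_2+D_3$, where $D_1=\cL[z\cdot f]$ and $D_2=\cL[(z\cdot f)^2/2]$. By \eqref{eq:comp}, $\|D_1\|\le C|z|$ and $\|D_2\|\le C|z|^2$.

If $a\in\cA_t$ and $|w|\le m(a)$, then $|\re z\cdot w|\le1$. So \eqref{eq:comp} gives
\[
\bigl|e^{z\cdot f}-1-z\cdot f-\tfrac12(z\cdot f)^2\bigr|_a\le C|z|^2m(a)^2\min\{1,|z|m(a)\}.
\]
If $a\notin\cA_t$, then $1\le m(a)^2/t$, and so
\[
\bigl|1+z\cdot f+\tfrac12(z\cdot f)^2\bigr|_a\le C\bigl(1+|z|^2m(a)^2\bigr)\le C\varrho^2m(a)^2,\qquad \min\{1,\varrho\, m(a)\}=1 .
\]
Summing over $a$ and using Lemma~\ref{lem:gap}(a), we get $\|D_3\|\le C\varrho^2\e(\varrho^{-2})\le C\varrho^2$. This proves the first claim. In particular, \eqref{eq:pert1} and \eqref{eq:pert2} apply if $\delta_0$ is small and $t_0$ is large. They give
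\[
\lambda=1+\ell(D_1g^*)+\ell(D_2g^*)+\Lambda(D_1,D_1)+O\bigl(\varrho^2\e(\varrho^{-2})+\varrho^3\bigr).
\]
By \eqref{eq:Lambda} and \eqref{eq:Gamma}, the explicit terms add up to $1+z\cdot\bar f+\frac12z\cdot\Gamma z$. Finally, $\varrho\le\e(\varrho^{-2})$ by \eqref{eq:eps}.

\noindent{\bf (b)} For $a\in\cA_t$, \eqref{eq:comp} gives $\|M_a(0)\|\le CW_a$ and $\|M_a(z)-M_a(0)\|\le C|z|W_a$. Also, $\ell(M_b(0)\Pi M_a(0)g^*)=\bvp^2\pi_a\pi_b$. Inserting \eqref{eq:pert1} into \eqref{eq:laplace}, we find
\begin{equation}\label{eq:expand}
\int e^{z\cdot w}\,\tilde\nu_r^{ab}(\dd w)=e^{r(\lambda-1)}\bigl(\bvp^2\pi_a\pi_b+O(\varrho W_aW_b)\bigr)+O\bigl(e^{-(1-q)r}W_aW_b\bigr).
\end{equation}
Write $r(\lambda-1-z\cdot\bar f)=\frac r2z\cdot\Gamma z+Q$. By (a), $|Q|\le Ct\varrho^2\e(\varrho^{-2})$. Since $\Gamma$ is positive definite and $|\re z|\le t^{-1/2}$, we have $\re(rz\cdot\Gamma z)\le C-ct|z|^2$. Decrease $\delta_0$ and increase $t_0$ until $\e(\varrho^{-2})$ is so small that
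\[
|e^{rz\cdot\Gamma z/2}|\,e^{|Q|}\le Ce^{-ct|z|^2}.
\]
By \eqref{eq:eps}, $|Q|+\varrho\le C(1+\sqrt t|z|)^3\e(t)$. Multiply \eqref{eq:expand} by $e^{-rz\cdot\bar f}$, whose modulus is at most $e^{C\sqrt t}$. Using $|e^Q-1|\le|Q|e^{|Q|}$ and $\pi_a\le CW_a$, we obtain
\[
|\Psi(z)|\le CW_aW_b\Bigl(\e(t)(1+\sqrt t|z|)^3e^{-ct|z|^2}+e^{C\sqrt t-ct}\Bigr).
\]
Since $|z|\le1$ and $\e(t)\ge t^{-1/2}$, this gives (b) with a smaller $c$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:semilocal}}

\begin{proof}
Write $\hat K(\xi)=\int e^{i\xi\cdot w}K(w)\,\dd w$. Choose a Schwartz probability density $K$ with $\hat K$ supported in $\{|\xi|\le\delta_0/2\}$. For example, take the normalized squared modulus of the Fourier transform of a smooth function supported in $\{|\xi|\le\delta_0/4\}$. The continuous function
\[
D(w)=(K*\tilde\nu_r^{ab})(w+r\bar f)-\bvp^2\pi_a\pi_b\,\mathfrak n_r(w)
\]
has Fourier transform
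\[
\hat D(\xi)=\hat K(\xi)\Psi(i\xi)+\bvp^2\pi_a\pi_b\,(\hat K(\xi)-1)\,e^{-r\xi\cdot\Gamma\xi/2}.
\]
We claim that for every multi-index $\alpha$ with $|\alpha|\le d+2$,
\begin{equation}\label{eq:deriv}
|\partial^\alpha\hat D(\xi)|\le CW_aW_b\,\e(t)\,t^{|\alpha|/2}e^{-ct|\xi|^2},\qquad\xi\in\R^{d+1}.
\end{equation}
For the first term of $\hat D$ we need only consider $|\xi|\le\delta_0/2$. If $t$ is large, Proposition~\ref{prop:transform}(b) applies on the polydisc of radius $t^{-1/2}/(d+1)$ around $i\xi$, and on this polydisc $|z|^2\ge|\xi|^2/2-1/t$. Cauchy's estimates and the Leibniz rule give the required bound.

For the second term, note that $|\hat K(\xi)-1|\le C|\xi|$ and that the derivatives of $\hat K$ are bounded. Hence the derivatives of order $\alpha$ of this term are at most $C\pi_a\pi_b\,t^{(|\alpha|-1)/2}e^{-ct|\xi|^2}$, which suffices by \eqref{eq:eps}.

By Fourier inversion, $|w^\alpha D(w)|\le\int|\partial^\alpha\hat D(\xi)|\,\dd\xi$. So \eqref{eq:deriv} yields
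\[
|D(w)|\le CW_aW_b\,\e(t)\,t^{-(d+1)/2}\bigl(1+|w|/\sqrt t\bigr)^{-d-2}.
\]
Put $w=(x,s-r\bvp)$ and integrate over $x\in\R^d$.
\end{proof}

\section{Proof of the CLT rates}\label{sec:proof}

For a random vector $Z$, let $\Delta_t(Z)=\sup_A|\P(Z\in A)-\gamma_t(A)|$, where $A$ ranges over the closed convex sets. Thus $\Delta(t)=\Delta_t(S_t)$. For such a set $A$ and $R\ge0$, let $A^R$ be the set of points within distance $R$ of $A$, and let $A^{-R}$ be the set of centers of closed balls of radius $R$ contained in $A$. Both sets are closed and convex. By the standard bound for Gaussian shells \cite[Section 3]{BR}, there is $C_1=C_1(d,\Sigma)$ such that
\begin{equation}\label{eq:shell}
\gamma_t(A^R\setminus A^{-R})\le C_1R/\sqrt t .
\end{equation}

\subsection{Proof of Theorem~\ref{th:main} at a blurred time}

Enlarge the probability space by a vector $(\eta,\zeta)\in\R^d\times\R$ with density $K$, independent of the initial point of the flow. Put $S_s=0$ for $s<0$.

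\begin{prop}\label{prop:blurred}
For all large $t$, $\Delta_t(S_{t-\zeta}+\eta)\le C\e(t)$.
\end{prop}

\begin{proof}
\begin{enumerate}[{\it Step 1.}]
\item {\it Decomposition into laps.} Let $y$ be the base point of the initial lap and let $u$ be the time remaining in that lap. The pair $(y,u)$ has law $\bvp^{-1}\ind_{\{0<u\le\vp(y)\}}\mu(\dd y)\,\dd u$. The events
\[
B_k=\{u+\vp_k\le t-\zeta<u+\vp_{k+1}\},\qquad k\ge0,
\]
are disjoint. On $B_k$ put $Z=V_k+\eta$. If moreover $a_0=a$ and $a_{k+1}=b$, then only the two incomplete laps separate $Z$ from $S_{t-\zeta}+\eta$. Hence
\begin{equation}\label{eq:boundary}
|S_{t-\zeta}+\eta-Z|\le R_{ab}:=\|v\|_\infty\bigl(m(a)+m(b)\bigr).
\end{equation}
Let $a,b\in\cA_t$. The substitution $\zeta=t-u-\vp_k-u'$ shows that
\[
\P(B_k,\ a_0=a,\ a_1,\dots,a_k\in\cA_t,\ a_{k+1}=b,\ Z\in\dd x)=\bvp^{-1}(K*\nu_k^{ab})(x,t)\,\dd x .
\]
Since $\int_{J_t}e^{-r}r^k/k!\,\dd r\le1$ for every $k$, it follows that
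\begin{equation}\label{eq:lower}
\sum_{k\ge0}\P(B_k,\ a_0=a,\ a_{k+1}=b,\ Z\in\dd x)\ge P_{ab}(x)\,\dd x,
\end{equation}
where $P_{ab}(x)=\bvp^{-1}\int_{J_t}(K*\tilde\nu_r^{ab})(x,t)\,\dd r$.

\item {\it Summing over the number of laps.} Apply Theorem~\ref{th:semilocal} with $s=t$ and integrate over $r\in J_t$. The quadratic weight has integral at most $C\sqrt t$, so
\[
\int_{\R^d}\Bigl|P_{ab}(x)-\bvp\,\pi_a\pi_b\int_{J_t}\mathfrak n_r(x,t-r\bvp)\,\dd r\Bigr|\,\dd x\le CW_aW_b\,\e(t).
\]
Let $r_0=t/\bvp$. For $r\in J_t$ we have $|\partial_r\mathfrak n_r(w)|\le Ct^{-1-(d+1)/2}e^{-c|w|^2/t}$. Therefore
\[
\int_{J_t}\int_{\R^d}|\mathfrak n_r-\mathfrak n_{r_0}|(x,t-r\bvp)\,\dd x\,\dd r\le C\int_\R\frac{|r-r_0|}{t^{3/2}}\,e^{-c(r-r_0)^2/t}\,\dd r\le\frac C{\sqrt t}.
\]
The integral of $\mathfrak n_{r_0}(x,t-r\bvp)$ over $x\in\R^d$ and $r\notin J_t$ is at most $Ce^{-ct}$. Finally, $\bvp\int_\R\mathfrak n_{r_0}(x,t-r\bvp)\,\dd r$ is the marginal density of $\mathfrak n_{r_0}$ in $x$. Its covariance is $r_0\bvp\Sigma=t\Sigma$, so it is the density of $\gamma_t$. We conclude that for every Borel set $B\subset\R^d$,
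\begin{equation}\label{eq:TV}
\Bigl|\int_BP_{ab}(x)\,\dd x-\pi_a\pi_b\,\gamma_t(B)\Bigr|\le CW_aW_b\,\e(t).
\end{equation}

\item {\it The incomplete laps.} Let $A$ be closed and convex. By \eqref{eq:boundary}, \eqref{eq:lower}, \eqref{eq:TV} and \eqref{eq:shell},
\begin{align*}
\P(S_{t-\zeta}+\eta\in A)&\ge\sum_{a,b\in\cA_t}\int_{A^{-R_{ab}}}P_{ab}(x)\,\dd x\\
&\ge\sum_{a,b\in\cA_t}\pi_a\pi_b\Bigl(\gamma_t(A)-\frac{C_1R_{ab}}{\sqrt t}\Bigr)-C\e(t)\ \ge\ \gamma_t(A)-C\e(t).
\end{align*}
The last step uses $\sum_a\pi_am(a)<\infty$, which also implies $\sum_{a\notin\cA_t}\pi_a\le C/\sqrt t$. The same argument, with the complement of $A^{R_{ab}}$ in place of $A^{-R_{ab}}$, gives
\[
\P(S_{t-\zeta}+\eta\notin A)\ge1-\gamma_t(A)-C\e(t).
\]
These two lower bounds together prove the proposition. In particular, the orbits discarded in \eqref{eq:lower} need no separate estimate.\qedhere
\end{enumerate}
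\end{proof}

\subsection{Removing the blur}

The difference $S_{t-\zeta}-S_t$ is not independent of $S_t$, so the usual smoothing inequality does not apply. The following variant needs only an independent bound on this difference.

\begin{lem}\label{lem:smooth}
Suppose that $|Z-Z'|\le R$, where the random variable $R$ is independent of $Z$. Then
\[
\Delta_t(Z)\le2\Delta_t(Z')+10C_1\E[R]/\sqrt t .
\]
\end{lem}

\begin{proof}
Let $R_0=4\E[R]$, so that $p_0=\P(R\le R_0)\ge\frac34$. For closed convex $A$,
\begin{align*}
\{Z'\in A^{R_0}\}&\supset\{R\le R_0,\ Z\in A\}\cup\{R>R_0,\ Z\in A^{-R}\},\\
\{Z'\in A^{-R_0}\}&\subset\{R\le R_0,\ Z\in A\}\cup\{R>R_0,\ Z\in A^{R}\}.
\end{align*}
By independence and \eqref{eq:shell}, the conditional probabilities of $\{Z\in A^{\pm R}\}$ given $R$ are within $\Delta_t(Z)+C_1R/\sqrt t$ of $\gamma_t(A)$. Similarly, the probabilities of $\{Z'\in A^{\pm R_0}\}$ are within $\Delta_t(Z')+C_1R_0/\sqrt t$ of $\gamma_t(A)$. The two inclusions therefore give
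\[
p_0\,|\P(Z\in A)-\gamma_t(A)|\le\Delta_t(Z')+(1-p_0)\Delta_t(Z)+C_1(R_0+\E[R])/\sqrt t .
\]
Take the supremum over $A$ and use $2p_0-1\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Lemma~\ref{lem:smooth} with $Z=S_t$, $Z'=S_{t-\zeta}+\eta$ and $R=\|v\|_\infty|\zeta|+|\eta|$. With Proposition~\ref{prop:blurred} and \eqref{eq:eps}, this proves \eqref{eq:main} for large $t$. For bounded $t$ it suffices to increase $C$. The three special cases follow from the identity
\[
\e(t)=t^{-1/2}\int_0^{\sqrt t}\sum_{a:\,m(a)>x}W_a\,\dd x .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th:converse}}

\begin{proof}
Half-spaces are convex, so we may treat each coordinate separately and assume that $d=1$. For $x>0$ put
\[
h(x)=E\bigl[V^2\ind_{\{|V|>x\}}\bigr],\qquad H(x)=\frac1x\int_0^xh(y)\,\dd y=E\bigl[V^2\min\{1,|V|/x\}\bigr].
\]
Then $H(x)\to0$ as $x\to\infty$, and $\mu(|V|>x)\le h(x)/x^2$. We observe the flow at an independent exponential time $\Theta$ with rate $\beta=x^{-2}$. Let $\xi=s/x$ with $s\in[1,2]$, and let $z=(i\xi,-\beta)$. All estimates below are for large $x$ and are uniform in $s$.

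\begin{enumerate}[{\it Step 1.}]
\item {\it The characteristic function of $S_\Theta$.} Define the events $B_k$ as before, with $\Theta$ in place of $t-\zeta$. The probability that none of them occurs is at most $\beta\E[u]=O(\beta)$. By stationarity of the flow, the label of the lap in progress at time $\Theta$ has law $(\pi_a)$. So the two incomplete laps have bounded expected length, and dropping them changes $\E[e^{i\xi S_\Theta}]$ by $O(1/x)$. By Lemma~\ref{lem:gap}(c),
\[
\E[e^{i\xi S_\Theta}]=\frac\beta{\bvp}\sum_{k\ge0}\ell\bigl(M\cL[e^{z\cdot f}]^kMg^*\bigr)+O(1/x),\qquad M=\sum_{a\in\cA}M_a(z).
\]
Since $\re(z\cdot w)\le0$ when $w_2\ge0$, \eqref{eq:comp} gives
\[
\cL[e^{z\cdot f}]=\cL+\cL[z\cdot f]+O(x^{-2}),\qquad M=\cL[\vp]+O(x^{-2}).
\]
Also $E[e^{z\cdot f}]=E[e^{i\xi V}]-\beta\bvp+O(x^{-3})$. By \eqref{eq:pert2} and \eqref{eq:Lambda}, the leading eigenvalue of $\cL[e^{z\cdot f}]$ is
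\[
\lambda=E[e^{z\cdot f}]-\xi^2\sum_{n\ge1}E[V\cdot V\circ\sigma^n]+O(x^{-3})=1-\beta\bvp\bigl(N(s)-\kappa(s)+O(1/x)\bigr),
\]
where
\[
N(s)=1+\tfrac12\Sigma s^2,\qquad \kappa(s)=\frac{x^2}{\bvp}\,E\bigl[e^{i\xi V}-1-i\xi V+\tfrac12\xi^2V^2\bigr].
\]
Taylor's formula gives $|\kappa(s)|\le CH(x)$. In particular $|\lambda|<1$ for large $x$, and we may sum over $k$ using \eqref{eq:pert1}. The result is
\begin{equation}\label{eq:exptime}
\E[e^{i\xi S_\Theta}]=\frac{\beta\bvp}{1-\lambda}+O(1/x)=\frac1{N(s)}+\frac{\kappa(s)}{N(s)^2}+O\bigl(H(x)^2+1/x\bigr).
\end{equation}

\item {\it Comparison with the Gaussian.} The function $\cos y-1+y^2/2$ is nonnegative, and it is at least $cy^2$ for $|y|\ge1$. Hence $\re\kappa(s)\ge c\,h(x)$. The mixture $\E[\gamma_\Theta]$ has characteristic function $1/N(s)$ at $\xi$.

Fix a nonzero smooth function $\psi\ge0$ supported in $[1,2]$, and let $\Phi(y)=\int\psi(s)\cos(sy)\,\dd s$. This is a Schwartz function, so it has finite total variation. Integrating by parts, we see that the integrals of $\Phi(\cdot/x)$ against the law of $S_\Theta$ and against $\E[\gamma_\Theta]$ differ by at most $C\E[\Delta(\Theta)]$. Now integrate the real part of \eqref{eq:exptime} against $\psi$. This gives
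\begin{equation}\label{eq:hineq}
h(x)\le C\bigl(\E[\Delta(\Theta)]+H(x)^2+1/x\bigr).
\end{equation}

\item {\it Conclusion.} Suppose that $\Delta(t)=O(t^{-\delta/2})$, so that $\E[\Delta(\Theta)]=O(x^{-\delta})$. Let $I(x)=xH(x)$. Since $H(x)\to0$, \eqref{eq:hineq} shows that for almost every large $x$,
\[
I'(x)=h(x)\le Cx^{-\delta}+\frac{1-\delta}2\cdot\frac{I(x)}x .
\]
Multiplying by $x^{-(1-\delta)/2}$ and integrating gives $I(x)=O(x^{1-\delta})$. Thus $h(x)\le H(x)=O(x^{-\delta})$, which is the first claim.

If $\Delta(t)=o(t^{-\delta/2})$, then $\E[\Delta(\Theta)]=o(x^{-\delta})$. We have just shown that $H(x)^2=O(x^{-2\delta})$, so \eqref{eq:hineq} gives $h(x)=o(x^{-\delta})$.\qedhere
\end{enumerate}
\end{proof}

\section{Discussions: remaining questions for flows}\label{sec:disc}

Mixing plays no role in Theorem~\ref{th:main} because the kernel $K$ removes every frequency at which the roof could resonate, at a cost of order $t^{-1/2}$. The following questions are not settled by this argument.

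\begin{enumerate}
\item An Edgeworth expansion requires accuracy $o(t^{-1/2})$, at which the blur can no longer be ignored. Which flows satisfying (G) and (H) with a third moment admit a first order expansion?
\item In the Lorentz gas with infinite horizon the free flight has infinite variance, and the normalization is $\sqrt{t\log t}$. Can a semi-local estimate like Theorem~\ref{th:semilocal} give the sharp rate there in continuous time?
\item We have not followed the dependence of the constant in \eqref{eq:main} on $d$. For a fixed Anosov flow, how fast must it grow with the dimension of the observable?
\end{enumerate}

\end{document}
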